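\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Rotating shrinkers for the fractional mean curvature flow]{Failure of Huisken type monotonicity for the fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct smooth convex bodies which rotate infinitely often while they shrink to a point under the fractional mean curvature flow, in every large dimension and for every sufficiently small order $s$. In this range the flow therefore has no Huisken type monotonicity formula, and its tangent flows need be neither homothetic nor unique.
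\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The fractional mean curvature flow}
In this paper, we study whether Huisken's monotonicity formula has an analogue for the fractional mean curvature flow. The question is stated as an open problem by Cesaroni and Novaga \cite[Section 1]{CN2}. We answer it in the negative for large dimension and small order.

Let $s\in(0,1)$ and let $K\subset\R^N$ be a convex body with outer unit normal $\nu$ at $X\in\partial K$. Put $\Pi=\{Y:(Y-X)\cdot\nu\le0\}$ and $c_N=2/|S^{N-1}|$. The \emph{fractional mean curvature} of $K$ at $X$ is
\begin{equation}\label{H}
H_K(X)=c_Ns\int_{\Pi\setminus K}\frac{dY}{|Y-X|^{N+s}}
=c_N\int_{\{|\xi|=1,\ \xi\cdot\nu<0\}}\ell(X,\xi)^{-s}\,d\xi,
\end{equation}
where $\ell(X,\xi)$ is the length of the chord of $K$ from $X$ in the direction $\xi$. This is the curvature of \cite{CRS} multiplied by $c_Ns/2$, a factor which only changes the unit of time. A family $K_t$ moves by \emph{fractional mean curvature flow} if its outer normal velocity is $-H_{K_t}$. See \cite{I,CMP} for weak solutions, \cite{JL} for classical ones and \cite{CSV} for neckpinches.

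For the classical flow, Huisken's formula \cite{H2} shows that every tangent flow shrinks homothetically, and convex bodies become round \cite{H1}. In the fractional setting there is a monotonicity formula for nonlocal minimal surfaces \cite{CRS}. For the flow, radial homothetic shrinkers were constructed in \cite{CN1}, and shrinking Lipschitz graphs were classified in \cite{CN2}. To our knowledge, it was not known for any $N\ge2$ and $s$ whether tangent flows must be homothetic.

Our main result, Theorem \ref{main}, is as follows. \emph{For every $N\ge N_0$ and $s<s_0(N)$ there are a smooth convex body $K$, a skew-symmetric matrix $J$ with $e^{2\pi J}=I$ and a number $\Omega\ne0$ such that
\begin{equation}\label{sol}
H_K(X)=X\cdot\nu+\Omega\,JX\cdot\nu\quad\text{on }\partial K,
\end{equation}
and $K$ is not invariant under the group $\{e^{aJ}\}_{a\in\R}$.} Such a body gives a nonconstant periodic orbit of the rescaled flow. This excludes every scale invariant monotone quantity that is constant only on homothetic solutions (Corollary \ref{nomono}). We do not compute $N_0$, and we make no claim about low dimensions or about $s$ close to $1$.

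The main tool is the perturbation method for $C^{1,\alpha}$-estimates of Caffarelli and Silvestre \cite{CS}, which Kim and Lee \cite[Theorem 6.3]{KL} developed for nonlocal parabolic equations. One subtracts an affine function, rescales, controls the tails by a growth bound $|x|^{1+\alpha}$, and compares by compactness with a model equation. We use it, in the blow-up form of Serra \cite{S}, on each facet of a polytope, with the order $s$ as the small parameter. The limit $s\to0$ of the flow was studied in \cite{CDNP}. Nearly polygonal shrinkers occur in Andrews' work \cite{A} on flows by small powers of the curvature.

\subsection{Outline}
In Section 2, we find a family of polytopes whose facets feel a nonzero total torque. Section 3 contains a Liouville theorem and a regularity lemma. In Section 4, we solve a penalized version of \eqref{sol} near these polytopes. In Section 5, we prove $C^{1,1/2}$-estimates which are uniform as $s\to0$ and show that the penalty vanishes. Section 6 gives the main theorem and its applications.

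\subsection{Notations and Definitions}
\begin{itemize}
\item $n=N-1$ and $\kappa=s^{3/4}$.
\item For a unit vector $v$, we set $\Pi_v=\{Y:Y\cdot v\le1\}$ and identify $v^\perp$ with $\R^n$.
\item The \emph{gauge} of a convex body $K$ with $0$ in its interior is the convex, positively $1$-homogeneous function $\phi$ with $K=\{\phi\le1\}$.
\item A point of $\partial K$ is \emph{regular} if it lies on the boundary of a ball contained in $K$. At such a point $\nu$ is unique and $H_K$ is finite. By Alexandrov's theorem, almost every boundary point is regular.
\item For $0\le s<1$, we set $L_s\eta(x)=\mathrm{p.v.}\int_{\R^n}(\eta(y)-\eta(x))|y-x|^{-n-1-s}\,dy$. Thus $L_0$ is a positive multiple of $-(-\Delta)^{1/2}$.
\item On $\mathbb C^5$ we use the real inner product $z\cdot z'=\operatorname{Re}\sum z_j\overline{z'_j}$.
\end{itemize}

\section{Polytopes with nonzero torque}

By \eqref{H}, $H_K\to1$ as $s\to0$. So every polytope circumscribed about the unit ball solves the limit of \eqref{sol} with $\Omega=0$. Formally, at order $s$ each facet turns at a rate given by the gradient of the curvature at its point of tangency. In this section we find polytopes for which these rates do not balance.

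Let $V=\{z\in\mathbb C^5:\sum z_j=0\}\cong\R^8$ and $\R^N=V\times\R^m$, where $m=N-8\ge1$. Put $J(z,y)=(iz,0)$ and $\zeta=e^{2\pi i/3}$. Let $G$ be the finite group generated by the permutations of $z_1,\dots,z_5$, the multiplication of $z$ by $\zeta$, and the signed permutations of $y_1,\dots,y_m$. It commutes with $J$. With $\mathbf 1=(1,\dots,1)$, we consider the unit vectors
$$\ba_j=\sqrt{\tfrac54}\,\bigl(e_j-\tfrac15\mathbf 1\bigr),\qquad
\bb_{jl}=\sqrt{\tfrac56}\,\bigl(e_j+e_l-\tfrac25\mathbf 1\bigr)\quad(j\ne l)$$
in $V$. For $\theta\in\R$, let $v_1=\ba_1$, $v_2=e^{i\theta}\bb_{12}$, and let $v_3$ be a coordinate vector of $\R^m$. We set $\cV_k=Gv_k$, $\cV=\cV_1\cup\cV_2\cup\cV_3$ and
$$P_\theta=\bigcap_{v\in\cV}\Pi_v=Q_\theta\times[-1,1]^m .$$
The polytope $Q_\theta\subset V$ is bounded, since the constraints from $\cV_1$ confine each $z_j$ to a triangle. By inspection,
\begin{equation}\label{fix}
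\text{every vector fixed by the stabilizer of $v_k$ in $G$ lies in }\operatorname{span}\{v_k,Jv_k\}.
\end{equation}
The turning rates are the continuous functions
$$F_k(\theta)=Nc_N\int_{\Pi_{v_k}\setminus P_\theta}\frac{Y\cdot Jv_k}{|Y-v_k|^{N+2}}\,dY,\qquad k=1,2.$$

We shall express them by Gaussian integrals over $V$. Let $\Gamma_t(y)=(t/2\pi)^4e^{-t|y|^2/2}$. For a finite set $S$ of unit vectors in $V$ and $v\in S$, we put
\begin{gather*}
R(v,S)=\{y\in V:\ y\cdot v\le1,\ \ y\cdot v'>1\text{ for all }v'\in S\setminus\{v\}\},\\
I_t(v,S)=\int_{R(v,S)}(y\cdot Jv)\,\Gamma_t(y-v)\,dy .
\end{gather*}

\begin{lemma}\label{laplace}
Let $S$ be linearly independent, and let $y_S=\sum_{v\in S}c_vv$ satisfy $y_S\cdot v=1$ for all $v\in S$. Suppose that $0<c_v<1$ for all $v\in S$. Then, as $t\to\infty$,
$$I_t(v,S)=C_S\,t^{-|S|/2}e^{-t(|y_S|^2-1)/2}\Bigl(\frac{c_v}{1-c_v}\,y_S\cdot Jv+o(1)\Bigr)$$
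locally uniformly in $S$, where $C_S>0$ does not depend on $v\in S$.
\end{lemma}

\begin{proof}
Integrating out the directions orthogonal to $S$ leaves the same integral over $\operatorname{span}S$. There we use the coordinates $\tau_{v'}=y\cdot v'-1$, $v'\in S$. On $R(v,S)$ we have
$$|y-v|^2=|y_S|^2-1+2(1-c_v)|\tau_v|+2\sum_{v'\ne v}c_{v'}|\tau_{v'}|+|y-y_S|^2 .$$
Replace $\tau$ by $\tau/t$ and apply dominated convergence. This gives the formula with $C_S^{-1}=(2\pi)^{|S|/2}\det(v\cdot v')^{1/2}\prod_{v\in S}c_v$.
\end{proof}

We now list the inner products in $\cV_1\cup\cV_2$. Between distinct vectors of $\cV_1$ they are $-\frac12,-\frac14,\frac18$. Between distinct vectors of $\cV_2$ they are $-\frac23,-\frac12,-\frac1{12},\frac16,\frac13$. The value $\frac13$ occurs exactly for disjoint index pairs with different powers of $\zeta$. Next, $\ba_1\cdot\bb_{12}=3/\sqrt{24}$ and $\ba_1\cdot\bb_{34}=-2/\sqrt{24}$. We define
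$$\theta_0=\arctan(2/\sqrt3),\qquad \gamma=3/\sqrt{56}=0.400\ldots>\tfrac13 .$$
For $l=0,1,2$ in this order, we obtain
$$\ba_1\cdot e^{i\theta_0}\zeta^l\bb_{12}=\gamma,\ -\tfrac32\gamma,\ \tfrac12\gamma,\qquad
\ba_1\cdot e^{i\theta_0}\zeta^l\bb_{34}=-\tfrac23\gamma,\ \gamma,\ -\tfrac13\gamma .$$
Put $v_2'=e^{i\theta}\zeta\bb_{34}$. At $\theta=\theta_0$ the largest inner product is thus $\gamma$, and it is attained exactly on the $G$-images of $\{v_1,v_2\}$ and $\{v_1,v_2'\}$. Moreover, at $\theta_0$,
\begin{equation}\label{signs}
v_2\cdot Jv_1=-\partial_\theta(v_1\cdot v_2)=\frac6{\sqrt{168}},\qquad
v_2'\cdot Jv_1=-\partial_\theta(v_1\cdot v_2')=-\frac1{\sqrt{168}} .
\end{equation}

We call the $G$-images of $S_*=\{v_1,v_2,v_2'\}$ \emph{special triples}. At $\theta_0$ they are exactly the triples with inner products $\gamma,\gamma,\frac13$, and $y_{S_*}=c\,v_1+c'(v_2+v_2')$ with
$$c=\tfrac{84}{85}\bigl(\tfrac43-2\gamma\bigr)=0.525\ldots,\qquad c'=\tfrac{84}{85}(1-\gamma)=0.592\ldots$$
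We put $d=c+2c'-1=0.709\ldots$, which is the value of $|y_{S_*}|^2-1$ at $\theta_0$.

\begin{lemma}\label{far}
There is some $\delta>0$ such that, for $\theta$ near $\theta_0$, we have $\dist(v,R(v,S))^2\ge d+\delta$ whenever $v\in S\subset\cV_1\cup\cV_2$, $|S|\ge3$ and $S$ is not a special triple.
\end{lemma}

\begin{proof}
A special triple has one element in $\cV_1$, and two elements in $\cV_2$ which are linked to it by pairs of the two different kinds above. Hence the three triples through a given element of a four-element set cannot all be special. Since $R(v,S)$ decreases as $S$ grows, we may assume that $|S|=3$.

Let $y\in R(v,S)$. If $v\cdot v'\le0$ for some $v'\in S$, then $|y-v|\ge(y-v)\cdot v'\ge1$. Otherwise $y'=y+(1-y\cdot v)v$ satisfies $y'\cdot v'\ge1$ for all $v'\in S$, and
$$|y-v|^2\ge|y'-v|^2=|y'|^2-1 .$$
Write $S=\{w_0,w_1,w_2\}$ with $w_1,w_2$ in the same orbit, and set $w=cw_0+c'(w_1+w_2)$. Then $y'\cdot w\ge1+d$. At $\theta_0$ we have $w_0\cdot w_1\le\gamma$, $w_0\cdot w_2\le\gamma$ and $w_1\cdot w_2\le\frac13$, and one of these inequalities is strict. So $|w|^2<1+d$ for $\theta$ near $\theta_0$. The result follows from $|y'|\ge(1+d)/|w|$.
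\end{proof}

\begin{thm}\label{torque}
There are $\theta_-<\theta_+$ and $N_0$ such that, for every $N\ge N_0$,
$$F_1(\theta_-)>F_2(\theta_-),\qquad F_1(\theta_+)<F_2(\theta_+),\qquad F_1+2F_2>0\ \text{ on }[\theta_-,\theta_+].$$
\end{thm}

\begin{proof}
For $k=1,2$, inclusion and exclusion gives
\begin{equation}\label{incl}
f_k(t,\theta):=\int_{(V\cap\Pi_{v_k})\setminus Q_\theta}(y\cdot Jv_k)\Gamma_t(y-v_k)\,dy
=\sum_{\substack{v_k\in S\subset\cV_1\cup\cV_2\\ |S|\ge2}}(-1)^{|S|}I_t(v_k,S).
\end{equation}
We take $\theta_-<\theta_0<\theta_+$ close to $\theta_0$, and first prove the three inequalities for $f_k$ and all large $t$. If $\dist(v,R(v,S))^2\ge a>a'>0$, then $I_t(v,S)=O(e^{-ta'/2})$.

For a pair with inner product $g>0$, Lemma \ref{laplace} applies with $c_v=1/(1+g)$ and $|y_S|^2-1=(1-g)/(1+g)$. This number decreases in $g$ and is less than $\frac12$ for $g$ near $\gamma$. For a pair with $g\le0$ the distance is at least $1$. So \eqref{incl} is dominated by the pairs with the largest inner product. By \eqref{signs}, these are the images of $\{v_1,v_2\}$ at $\theta_-$, and the images of $\{v_1,v_2'\}$ at $\theta_+$. By \eqref{signs} again, for large $t$ we get $f_1>0>f_2$ at $\theta_-$ and $f_1<0<f_2$ at $\theta_+$.

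Since $|\cV_1|=15$ and $|\cV_2|=30$, we have
$$15(f_1+2f_2)=\sum_{|S|\ge2}(-1)^{|S|}\sum_{v\in S}I_t(v,S).$$
The pairs cancel exactly in this sum. Indeed, for $S=\{v,v'\}$ the vector $\int_{R(v,S)}y\,\Gamma_t(y-v)\,dy$ has the form $av+bv'$. The reflection which exchanges $v$ and $v'$ then shows that
$$I_t(v,S)+I_t(v',S)=b\,(v'\cdot Jv+v\cdot Jv')=0 .$$
For $S_*$ at $\theta_0$, we use $\sum c_v\,y_{S_*}\cdot Jv=y_{S_*}\cdot Jy_{S_*}=0$ and \eqref{signs} to obtain
$$\sum_{v\in S_*}\frac{c_v}{1-c_v}\,y_{S_*}\cdot Jv=\Bigl(\frac1{1-c}-\frac1{1-c'}\Bigr)\frac{5cc'}{\sqrt{168}}<0 .$$
All special triples give the same contribution, and by Lemma \ref{far} the remaining sets are negligible. Hence there is some $t_0$ such that $f_1+2f_2>0$ for $t\ge t_0$ and $\theta\in[\theta_-,\theta_+]$.

Finally, $|Z|^{-N-2}$ is a constant multiple of $\int_0^\infty t^{N/2}e^{-t|Z|^2/2}\,dt$. By oddness, the Gaussian integral of $Y\cdot Jv_k$ over the half-space vanishes, and its integral over $P_\theta$ factors. Therefore
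$$F_k(\theta)=C_N\int_0^\infty q(t)^mf_k(t,\theta)\,dt,\qquad q(t)=\frac1{\sqrt{2\pi}}\int_{-\sqrt t}^{\sqrt t}e^{-a^2/2}\,da,$$
with $C_N>0$. The functions $f_k$ are bounded, continuous and independent of $m$, and $q$ is strictly increasing. So
$$C_N^{-1}(F_1+2F_2)\ge c_1q(t_0+1)^m-C_1q(t_0)^m$$
with $c_1,C_1>0$ independent of $m$ and $\theta$. This is positive for large $m$. The other two inequalities follow in the same way.
\end{proof}

From now on $N\ge N_0$ is fixed, and all constants may depend on it.

\section{Preliminary estimates}

In this section we prepare a Liouville theorem for the model equation on a facet, and a regularity lemma for convex solutions.

\begin{lemma}\label{liouville}
Let $\sigma\in[0,1]$ and let $w$ be convex.

$(a)$ Let $b\in\R^n$. If $|w|\le C(1+|x|)^{3/2}$ on $\R^n$ and
$$\int\bigl\{(1-\sigma)w+\sigma\bigl((x+b)\cdot\nabla w-w\bigr)\bigr\}\Delta\eta=\sigma c_N\int w\,L_0\Delta\eta$$
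for all $\eta\in C_c^\infty(\R^n)$, then $w$ is affine.

$(b)$ If $|w|\le C|x|^{3/2}$ on $B_2$, and the left-hand side above with $b=0$ vanishes for all $\eta\in C_c^\infty(B_2)$, then $w=0$.
\end{lemma}

\begin{proof}
Let $\mu=\Delta w$, which is a nonnegative measure. A convex harmonic function is affine, so in both cases it suffices to show that $\mu=0$.

$(a)$ We have $\mu(B_R)\le CR^{n-1/2}$ for $R\ge1$, so $(1+|x|)^{-n-1}\in L^1(\mu)$. Integration by parts gives
\begin{equation}\label{dual}
\int\eta\,d\mu=\sigma\int\bigl\{\dv((x+b)\eta)+c_NL_0\eta\bigr\}\,d\mu .
\end{equation}
Write $c_NL_0=-a(-\Delta)^{1/2}$. The Poisson kernel $\eta=(a^2+|x+b|^2)^{-(n+1)/2}$ makes the expression in braces vanish. It is admissible in \eqref{dual} by dominated convergence, since its smooth truncations $\eta_R$ at radius $R$ satisfy
$$|\eta_R|+|x||\nabla\eta_R|+|L_0\eta_R|\le C(1+|x|)^{-n-1}$$
uniformly in $R\ge1$. Hence $\mu=0$.

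$(b)$ Take $0\le\eta\in C_c^\infty(B_2)$ and put $g(t)=t^{-n}\int\eta(x/t)\,d\mu$ for $0<t\le1$. The same integration by parts gives $g+\sigma tg'=0$. So either $\sigma=0$ and $g=0$, or $g(t)=g(1)t^{-1/\sigma}$. The bound on $w$ gives $g(t)\le Ct^{-1/2}$, and thus $g(1)=0$.
\end{proof}

Next we recall the curvature of a graph. Suppose that in some open set $K$ coincides with
$$\tilde K=\{x+zv:\ x\in v^\perp,\ z\le h-\tilde u(x)\},$$
where $\tilde u$ is bounded. Let $X=x+(h-\tilde u(x))v$ lie in this open set, with $\tilde u$ differentiable at $x$. Integrating in $z$, we obtain
\begin{equation}\label{graph}
H_K(X)=c_Ns\,\cN\tilde u(x)+T(X),\qquad T(X)=c_Ns\int\frac{\chi_{\tilde K}(Y)-\chi_K(Y)}{|Y-X|^{N+s}}\,dY,
\end{equation}
where $\Psi(a)=\int_0^a(1+t^2)^{-(N+s)/2}\,dt$ and
$$\cN\tilde u(x)=\int_{\R^n}\Bigl\{\Psi\Bigl(\frac{\tilde u(x+y)-\tilde u(x)}{|y|}\Bigr)-\Psi\Bigl(\frac{\nabla\tilde u(x)\cdot y}{|y|}\Bigr)\Bigr\}\frac{dy}{|y|^{n+s}} .$$

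We shall use the following special case of \cite[Theorem 4]{MP}.

\begin{thm}[Mikulevi\v cius and Pragarauskas]\label{MP}
Let $s,\alpha\in(0,1)$ with $s+\alpha\ne1$. Let $a(x,y)$ be measurable, with $\inf a>0$ and $\sup_y\|a(\cdot,y)\|_{C^\alpha(\R^n)}<\infty$, and set
$$LU(x)=\int_{\R^n}\bigl(U(x+y)-U(x)-\nabla U(x)\cdot y\bigr)\frac{a(x,y)}{|y|^{n+1+s}}\,dy .$$
For every measurable $g$ with $\sup_t\|g(\cdot,t)\|_{C^\alpha}<\infty$, the problem $\partial_tU=LU+g$ in $\R^n\times[0,1]$, $U(\cdot,0)=0$, understood in time-integrated form, has a unique solution with $\sup_t\|U(\cdot,t)\|_{C^{1+s+\alpha}}<\infty$. This norm is at most $C\sup_t\|g(\cdot,t)\|_{C^\alpha}$.
\end{thm}

If $a$ and $g$ are bounded in $C^\alpha$ for an arbitrary $\alpha>0$, then $U$ is bounded in $C^{1+s+\alpha'}$ for every $\alpha'<\alpha$. This follows by induction on $\lceil\alpha\rceil$, on applying the theorem to difference quotients in $x$. The term in which the quotient falls on $a$ is controlled, for small $\ep>0$, by
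$$\|U(\cdot+y)-U-y\cdot\nabla U\|_{C^\beta}\le C\min\{|y|^{1+s+\ep},|y|\}\,\|U\|_{C^{1+s+\beta+\ep}}.$$
The next lemma is a bootstrap of the kind introduced in \cite{BFV}.

\begin{lemma}\label{smooth}
Let $f$ be smooth. If a convex body $K$ satisfies $H_K(X)=f(X,\nu)$ at all regular points, then $\partial K$ is of class $C^\infty$.
\end{lemma}

\begin{proof}
Let $X$ be regular, $Y\in\partial K$ and $\delta=(X-Y)\cdot\nu$. The ball $B_\delta(Y)$ lies in $\Pi$, and at least half of it lies outside $K$. Since $H_K(X)\le C$, we get $\delta\le C|X-Y|^{1+s/N}$. Regular points are dense, so $\partial K\in C^{1,s/N}$. By Fatou's lemma, $H_K\le f$ on all of $\partial K$.

Suppose now that $\partial K\in C^{1+\alpha}$ for some $\alpha>0$. We use \eqref{graph} over a small ball, with $\tilde u\in C_c^{1+\alpha}(\R^n)$. Then $\cN\tilde u=L\tilde u$, where
$$a(x,y)=\int_0^1\Psi'\Bigl(\frac{t(\tilde u(x+y)-\tilde u(x))+(1-t)\nabla\tilde u(x)\cdot y}{|y|}\Bigr)dt$$
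is bounded below, and is bounded in $C^\alpha$ uniformly in $y$. For a cutoff $\eta\ge0$ supported in the ball, the function $w=\eta\tilde u$ satisfies
$$Lw=\eta L\tilde u+\tilde uL\eta+\int(\eta(x+y)-\eta(x))(\tilde u(x+y)-\tilde u(x))\frac{a(x,y)}{|y|^{n+1+s}}\,dy .$$
The last two terms belong to $C^\alpha(\R^n)$, and $T$ is smooth. So there is some $g\in C^\alpha(\R^n)$ with $Lw\le g$ everywhere, and with equality wherever $w$ is touched from above by a $C^2$ function. Hence $tw$ is a viscosity solution of $\partial_tU=LU+w-tg$.

Let $U$ be the solution of this equation given by Theorem \ref{MP}. Its mollifications solve the equation up to a uniformly small error. Comparing $tw$ with these mollifications plus or minus $\delta(\sqrt{1+|x|^2}+Ct)$, and letting $\delta\to0$, we find $tw=U$. Thus $\partial K\in C^{1+\alpha+s/2}$, and we conclude by iteration.
\end{proof}

\section{Penalized shrinkers by approximation}

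In this section we solve \eqref{sol} up to a penalty term which keeps $K$ close to a polytope. The positions of the facets and the angular speed are among the unknowns.

We fix a small $r_0>0$ and a large $R_0$ such that $P_\theta\subset B_{R_0/2}$ and $P_\theta\cap B_{8r_0}(v)=\Pi_v\cap B_{8r_0}(v)$ for all $v\in\cV$ and $\theta\in[\theta_-,\theta_+]$. By \eqref{H}, there is some $C_0$ with $|H_{P_\theta}(v)-1|\le C_0s$ for these $v$ and $\theta$. We set
$$M=C_0+\max|F_1|+\max|F_2|+2,\qquad \cB=[-M,M]^4\times[\theta_-,\theta_+].$$
For $p=(\rho_1,\rho_2,\rho_3,\omega,\theta)\in\cB$, let $h_k=1+s\rho_k$ and
$$\phi_p(X)=\max_k\max_{v\in\cV_k}\frac{X\cdot v}{h_k},\qquad
\|\psi\|_p=\sup_{|\xi|=1}\frac{|\psi(\xi)|}{(s+\dist(\xi,\cV))^{3/2}} .$$
Let $\cC$ be the set of gauges of $G$-invariant convex bodies $K$ with $B_{1/2}\subset K\subset\overline B_{R_0}$. It is a compact convex subset of $C(S^{N-1})$. For $\phi\in\cC$ and $\psi=\phi-\phi_p$, we put
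$$D_k=\psi(v_k),\qquad E_k=\psi(v_k+sJv_k)-\psi(v_k).$$

We approximate the flow by a threshold scheme as in \cite{CSo}. For fixed $s$ and small $\ep>0$, let $g_\ep(Y)=(\ep+|Y|)^{-N-s}$ and
$$S_\ep K=\Bigl\{g_\ep*\chi_K\ge\frac12\int_{\R^N}g_\ep\Bigr\},\qquad
\frac1\tau=c_Ns\int_{\R^n}(\ep+|y|)^{-N-s}\,dy .$$
Then $\tau=C_s\ep^{1+s}=o(\ep)$. As observed in \cite{CNR}, such a scheme preserves convexity. Indeed $g_\ep^{-1/(N+s)}$ is convex, so the Borell--Brascamp--Lieb inequality \cite{BL} shows that $(g_\ep*\chi_K)^{-1/s}$ is convex. For small $\ep$, the inequality defining $S_\ep K$ is strict near the origin, uniformly on $\cC$. Hence $S_\ep K\subset K$ is a $G$-invariant convex body which depends continuously on $K$. We denote by $\Phi_\ep(\phi,p)$ the gauge of $e^{\tau(I+s\omega J)}S_\ep K$.

\begin{lemma}\label{consistent}
Let $(\phi_\ep,p_\ep)\to(\phi,p)$ in $\cC\times\cB$ along a sequence $\ep\to0$, and let $K_\ep$, $K$ be the corresponding bodies. For every regular $X\in\partial K$ there are $X_\ep\in\partial K_\ep$ with $X_\ep\to X$ and
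$$\frac{\Phi_\ep(\phi_\ep,p_\ep)(X_\ep)-1}{\tau}\longrightarrow\mu_*:=\frac{H_K(X)-X\cdot\nu-s\omega JX\cdot\nu}{X\cdot\nu}.$$
\end{lemma}

\begin{proof}
Let $B_{2\varrho}(X-2\varrho\nu)\subset K$, and let $X_\ep$ be a point of $\partial K_\ep$ nearest to $X-\varrho\nu$. Then $X_\ep\to X$, the normals $\nu_\ep$ converge to $\nu$, and $K_\ep$ contains a ball of radius $\varrho/2$ tangent at $X_\ep$. Let $\Pi^\ep$ be the supporting half-space there.

Take $Z_\ep=X_\ep+\tau\xi_\ep$ with $\xi_\ep\to\xi$. Since $\tau=o(\ep)$, integration over a slab of signed width $\tau\xi_\ep\cdot\nu_\ep$ gives
$$c_Ns\Bigl(\frac12\int g_\ep-g_\ep*\chi_{\Pi^\ep}(Z_\ep)\Bigr)\to\xi\cdot\nu .$$
Also $g_\ep(Y-Z_\ep)\le|Y-X_\ep|^{-N-s}$ for small $\ep$. By the interior ball, the integral of this function over $(\Pi^\ep\setminus K_\ep)\cap B_\delta(X_\ep)$ is at most $C\delta^{1-s}$. So $c_Ns\,g_\ep*\chi_{\Pi^\ep\setminus K_\ep}(Z_\ep)\to H_K(X)$. Consequently $Z_\ep$ is eventually inside $S_\ep K_\ep$ if $\xi\cdot\nu+H_K(X)<0$, and outside if $\xi\cdot\nu+H_K(X)>0$.

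We apply this to $Z_\ep=(1-\mu\tau)e^{-\tau(I+s\omega_\ep J)}X_\ep$. This point is eventually inside for $\mu>\mu_*$ and outside for $\mu<\mu_*$, which is the assertion.
\end{proof}

\begin{thm}\label{penalized}
For every small $s$ there are $\phi\in\cC$, $p\in\cB$ and $\lambda\in[0,\infty)$ with the following properties, where $K=\{\phi\le1\}$.

$(a)$ $\|\phi-\phi_p\|_p\le\kappa$, and equality holds if $\lambda>0$.

$(b)$ At every regular point of $\partial K$,
\begin{equation}\label{pen}
H_K(X)=\bigl(1+\lambda(1-\phi_p(X))\bigr)X\cdot\nu+s\omega JX\cdot\nu .
\end{equation}

$(c)$ If $\pm D_k>0$, then $\rho_k=\pm M$. If $\pm E_1>0$, then $\omega=\mp M$. If $\pm(E_1-E_2)>0$, then $\theta=\theta_\pm$.
\end{thm}

\begin{proof}
Let $\pi$ be the nearest point projection onto $\cB$. With $\Phi_\ep=\Phi_\ep(\phi,p)$, we consider the map
$$(\phi,p)\mapsto\Bigl(t\Phi_\ep+(1-t)\phi_p,\ \ \pi\bigl(p+(D_1,D_2,D_3,-E_1,E_1-E_2)\bigr)\Bigr),$$
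where $t=\kappa/\max\{\kappa,\|\Phi_\ep-\phi_p\|_p\}$. The first component is a $G$-invariant gauge within $C\kappa$ of $\phi_p$ on the unit sphere. So for small $s$ this is a continuous map of $\cC\times\cB$ into itself. By Schauder's theorem it has a fixed point $(\phi_\ep,p_\ep)$.

Put $\lambda_\ep=(1-t)/(t\tau)$. Then $(\phi_\ep,p_\ep,\lambda_\ep)$ satisfies $(a)$, $(c)$ and
$$\Phi_\ep-\phi_\ep=\tau\lambda_\ep(\phi_\ep-\phi_{p_\ep}).$$
Along a sequence $\ep\to0$, it converges to some $(\phi,p,\lambda)$ with $\lambda\in[0,\infty]$, and $(a)$ and $(c)$ persist. By Lemma \ref{consistent}, $\lambda_\ep(1-\phi_{p_\ep}(X_\ep))\to\mu_*$ for every regular $X$. If $\lambda>0$, then $\phi\ne\phi_p$ by $(a)$, so $\phi_p(X)\ne1$ at some regular point. This shows that $\lambda<\infty$, and $(b)$ follows.
\end{proof}

\section{$C^{1,1/2}$-estimates and Global estimates}

The aim of this section is to show that $\lambda=0$ for small $s$. We take any sequence $s\to0$, together with solutions from Theorem \ref{penalized}, and pass to subsequences freely. Constants do not depend on $s$. We may assume that $p$ converges and that $1/(1+\lambda)\to\sigma\in[0,1]$.

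Fix $k$ and write $v=v_k$. For $k=2$, the spaces $v^\perp$ are identified by the rotations $e^{\theta J}$. Near $v$ we have $K=\{x+zv:z\le h_k-u(x)\}$, where $u$ is convex on $\{|x|<4r_0\}$. On this graph $\phi-\phi_p=u/h_k$. So Theorem \ref{penalized}$(a)$ and convexity give
\begin{equation}\label{growth}
|u|\le C\kappa(s+|x|)^{3/2},\qquad|\nabla u|\le C\kappa(s+|x|)^{1/2}\qquad\text{for }|x|\le r_0 .
\end{equation}
We set $\tilde u=u\chi_{B_{r_0}}$ and
$$w_r(x)=\frac{\tilde u(rx)}{\kappa r^{3/2}},\qquad s\le r\le\frac{r_0}4,\qquad\text{so that}\qquad|w_r|\le C\Bigl(\frac sr+|x|\Bigr)^{3/2}.$$

\begin{lemma}\label{linear}
There are numbers $A_k,B_k$ with $|A_k/s+\rho_k|\le C_0+o(1)$, $B_3=0$ and
$$B_k/s=F_k(\theta)+\omega+o(1)\qquad(k=1,2),$$
such that the following holds. If $\eta\in C_c^\infty(\R^n)$ is fixed and $r\operatorname{supp}\eta\subset B_{r_0/2}$, then, uniformly in $r$,
\begin{equation}\label{weak}
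\begin{split}
\lambda\Bigl(\int w_r\eta+o(1)\Bigr)&+\int\Bigl(\bigl(x+\tfrac{s\omega}rJv\bigr)\cdot\nabla w_r-w_r\Bigr)\eta-\frac{c_Ns}{r^{1+s}}\int w_rL_s\eta\\
&=\frac1{\kappa r^{3/2}}\int(A_k+rB_k\,x\cdot Jv)\eta+o(1).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{graph}. Since $K=\tilde K$ in $B_{r_0}(v)$, we have $|\nabla T|+|D^2T|\le Cs$ in $B_{3r_0/4}(v)$. In the integrals for $T(v)$ and $\nabla T(v)$, taken outside $B_{r_0}(v)$, replacing $\tilde K$ and $K$ by $\Pi_v$ and $P_\theta$ costs $O(s\kappa)$. Hence
$$T(h_kv)=H_{P_\theta}(v)+O(s\kappa),\qquad\nabla T(h_kv)\cdot Jv=s(F_k(\theta)+o(1))\quad(k=1,2).$$
By symmetry and \eqref{fix}, $\nabla T(h_kv)\in\operatorname{span}\{v,Jv\}$. We put $A_k=T(h_kv)-h_k$, and $B_k=\nabla T(h_kv)\cdot Jv+s\omega$ for $k=1,2$. For $k=3$ we have $Jv=0$.

On the graph, with $W=\sqrt{1+|\nabla u|^2}$,
$$W\,X\cdot\nu=h_k-u+x\cdot\nabla u,\qquad W\,JX\cdot\nu=-x\cdot Jv+JX\cdot\nabla u .$$
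We insert this in \eqref{pen} and expand $T$ at $h_kv$. By \eqref{growth}, each of the errors $|\nabla u|^2$, $s|x|^2$, $s|u|$ and $s(s+|x|)|\nabla u|$ is at most $Cs^{1/4}\kappa(s+|x|)^{3/2}$. So, almost everywhere in $B_{r_0/2}$,
\begin{equation}\label{point}
\begin{split}
\lambda u\,(1+o(1))&+(x+s\omega Jv)\cdot\nabla u-u-c_Ns\,\cN\tilde u\\
&=A_k+B_k\,x\cdot Jv+o(\kappa)(s+|x|)^{3/2}.
\end{split}
\end{equation}

Let $\eta_r=\eta(\cdot/r)$. We truncate the integral $\cN\tilde u$ to $|y|>\delta$, where the gradient term cancels by oddness. By convexity, the truncated integrals increase as $\delta\downarrow0$. Symmetrization and monotone convergence give
$$\int\eta_r\,\cN\tilde u=\frac12\iint\Psi\Bigl(\frac{\tilde u(y)-\tilde u(x)}{|y-x|}\Bigr)\frac{\eta_r(x)-\eta_r(y)}{|y-x|^{n+s}}\,dx\,dy .$$
The slopes which occur here are at most $C\kappa\min\{1,|y-x|^{-1}\}$. Moreover $|\Psi(a)-a|\le C|a|^3$ and $r^{-s}\le s^{-s}\le2$. Thus the right-hand side equals
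$$\int\tilde u\,L_s\eta_r+O(\kappa^3r^n|\log s|).$$
Since $s\kappa^3|\log s|=o(\kappa r^{3/2})$, we obtain \eqref{weak} by integrating \eqref{point} against $\eta_r/(\kappa r^{n+3/2})$.
\end{proof}

The equation is of the same order as its nonlocal term at the scale $r=s$, which we treat first.

\begin{lemma}\label{bottom}
For $k=1,2,3$, we have $w_s\to0$ locally uniformly. If $\lambda=0$ along the sequence, then $F_k(\theta)+\omega\to0$ for $k=1,2$.
\end{lemma}

\begin{proof}
By \eqref{growth}, along a subsequence $w_s$ converges locally uniformly to a convex function $w$ with $|w|\le C(1+|x|)^{3/2}$. The gradients converge almost everywhere and are locally bounded.

If $\int\eta=0$, then $|L_s\eta|\le C(1+|x|)^{-n-2}$. So the growth bound controls the tails, and $\int w_sL_s\eta\to\int wL_0\eta$. We test \eqref{weak} with $\Delta\eta$, which removes the affine term, and divide by $1+\lambda$. Since $s^{-s}\to1$, the limit is the equation of Lemma \ref{liouville}$(a)$. Hence $w$ is affine, and by \eqref{fix}
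$$w=\alpha_k+\beta_k\,x\cdot Jv_k,\qquad\beta_3=0 .$$
By the homogeneity of $\phi-\phi_p$, we have $D_k/(\kappa s^{3/2})\to\alpha_k$ and $E_k/(\kappa s^{3/2})\to\beta_k$.

Next take an even $\eta$ with $\int\eta=1$. Since $w_s$ vanishes for $|x|>r_0/s$ and $|L_s\eta|\le C(1+|x|)^{-n-1}$, we have $|\int w_sL_s\eta|\le Cs^{-1/2}$. Multiplying \eqref{weak} by $\kappa s^{1/2}$, we get
$$\lambda s^{5/4}(\alpha_k+o(1))=A_k/s+o(1).$$
If $\pm\alpha_k>0$, then $\rho_k=\pm M$ by Theorem \ref{penalized}$(c)$, and so $\pm A_k/s\le-1$. This is impossible because $\lambda\ge0$. Thus $\alpha_k=0$.

For $k=1,2$, take an odd $\eta$ with $\int\eta\,x\cdot Jv=1$. Multiplying \eqref{weak} by $\kappa s^{-1/2}=s^{1/4}$, we get
\begin{equation}\label{slope}
\lambda s^{1/4}(\beta_k+o(1))=F_k(\theta)+\omega+o(1).
\end{equation}
If $\pm\beta_1>0$, then $\omega=\mp M$, which contradicts \eqref{slope} for $k=1$. If $\pm(\beta_1-\beta_2)>0$, then $\theta=\theta_\pm$, where $\pm(F_1-F_2)<0$ by Theorem \ref{torque}. This contradicts the difference of the two relations \eqref{slope}. Hence $\beta_1=\beta_2=0$.

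The last assertion is \eqref{slope} with $\lambda=0$.
\end{proof}

\begin{thm}\label{facet}
For $k=1,2,3$, we have $|u(x)|\le o(\kappa)(s+|x|)^{3/2}$ uniformly for $|x|\le r_0/4$.
\end{thm}

\begin{proof}
Suppose that $|u(x_s)|\ge\delta\kappa(s+|x_s|)^{3/2}$ along a subsequence, for some $\delta>0$. Put $r=|x_s|$. By Lemma \ref{bottom}, $s/r\to0$. Along a further subsequence, $w_r$ converges uniformly on $B_2$ to a convex function $w$ with $|w|\le C|x|^{3/2}$ and $\max_{|x|=1}|w|\ge\delta$.

We test \eqref{weak} with $\Delta\eta$, $\eta\in C_c^\infty(B_2)$, and divide by $1+\lambda$. The integrals $\int w_rL_s\Delta\eta$ are bounded, and $s/r^{1+s}\to0$. So Lemma \ref{liouville}$(b)$ gives $w=0$, a contradiction.
\end{proof}

It remains to carry the estimate from the centers of the facets to the edges.

\begin{thm}\label{global}
We have $\|\phi-\phi_p\|_p=o(\kappa)$. In particular, $\lambda=0$ for all small $s$.
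\end{thm}

\begin{proof}
By Theorem \ref{facet}, it suffices to show that $\phi_p=1+o(\kappa)$ uniformly on $\partial K$. The supporting hyperplanes at $x=0$ and \eqref{growth} give $X\cdot v\le1+o(\kappa)$ for all $X\in K$ and $v\in\cV$. This is the upper bound.

For the lower bound, first let $X\in\partial K$ be touched from inside by a ball of radius $s$. We claim that $\phi_p(X)\ge1-o(\kappa)$, and for this we may assume that $\phi_p(X)\le1$. By \eqref{H},
$$H_K(X)\le s^{-s}H_{B_1}=1+O(s|\log s|).$$
The penalty term in \eqref{pen} is nonnegative at $X$, so
\begin{equation}\label{support}
\max_{Y\in K}Y\cdot\nu=X\cdot\nu\le1+o(\kappa).
\end{equation}
Now $K\supset(1-C\kappa)P_\theta$, and every unit vector outside $\cV$ is an interior point of $P_\theta$. By compactness, $\nu$ makes an angle $\vartheta=o(1)$ with some $v\in\cV$. By Theorem \ref{facet}, $K$ contains a disc $\{x+(1-o(\kappa))v:|x|\le r_0/4\}$. Hence
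$$X\cdot\nu\ge(1-o(\kappa))\cos\vartheta+\tfrac{r_0}4\sin\vartheta .$$
Together with \eqref{support}, this gives $\vartheta=o(\kappa)$ and $X\cdot\nu\ge1-o(\kappa)$. So $X\cdot v\ge1-o(\kappa)$, which proves the claim.

For a general $X\in\partial K$, the segment from $0$ to $X$ contains a point $Z$ with $\dist(Z,\partial K)=s$. By the claim, $\phi_p(X)\ge\phi_p(Z)\ge1-o(\kappa)-Cs$. This is the lower bound. The last statement follows from Theorem \ref{penalized}$(a)$.
\end{proof}

\section{Rotating shrinkers and Applications}

We can now prove the main result.

\begin{thm}\label{main}
There is some $N_0$ with the following property. For every $N\ge N_0$ there are $s_0,c,C>0$ such that, for each $s\in(0,s_0)$, equation \eqref{sol} has a solution $(K,\Omega)$ in which $K\subset\R^N$ is a convex body with $C^\infty$ boundary and centroid $0$,
$$cs\le|\Omega|\le Cs,$$
and the group $\{a\in\R:e^{aJ}K=K\}$ is discrete. The family
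\begin{equation}\label{flow}
K_t=R(t)\,e^{\Omega\log R(t)\,J}K,\qquad R(t)=\bigl((1+s)|t|\bigr)^{\frac1{1+s}},\quad t<0,
\end{equation}
is a smooth fractional mean curvature flow which shrinks to the origin at $t=0$ and is not homothetic on any time interval.
\end{thm}

\begin{proof}
By Theorems \ref{penalized} and \ref{global}, for small $s$ we have a convex body $K$ which satisfies \eqref{sol} at its regular points, with $\Omega=s\omega$. By Lemma \ref{smooth} it is smooth, so \eqref{sol} holds everywhere. Its centroid is $0$ because $G$ fixes no other vector. By Lemma \ref{bottom},
$$3\omega=-\bigl(F_1(\theta)+2F_2(\theta)\bigr)+o(1).$$
So Theorem \ref{torque} gives $-M\le\omega\le-c$ for small $s$.

For a fixed small $a>0$, we have
$$\phi(e^{aJ}v_1)-\phi(v_1)=\cos a-1+O(\kappa)\ne0 .$$
Hence $\{a:e^{aJ}K=K\}$ is a proper closed subgroup of $\R$, and is therefore discrete.

Finally, $R'=-R^{-s}$. At the point of $\partial K_t$ corresponding to $X\in\partial K$, the normal velocity is
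$$R'(X\cdot\nu+\Omega JX\cdot\nu)=-R^{-s}H_K(X)=-H_{K_t}.$$
The bodies $K_t/R(t)$ have equal volumes and centroids, and they are not constant on any interval. So the flow is not homothetic on any interval.
\end{proof}

\subsection{Monotonicity formulas}
For the classical flow, Huisken's quantity
$$\Theta(E,\tau)=(4\pi\tau)^{-n/2}\int_{\partial E}e^{-|X|^2/4\tau}$$
has the three properties below, with $2$ in place of $1+s$. In the fractional case we assume nothing else about $\Theta$, not even continuity or rotation invariance.

\begin{cor}\label{nomono}
Let $N\ge N_0$ and $s<s_0(N)$. There is no real-valued function $\Theta(E,\tau)$, defined for smooth convex bodies $E\subset\R^N$ and $\tau>0$, such that

$(a)$ $\Theta(rE,r^{1+s}\tau)=\Theta(E,\tau)$ for all $r>0$;

$(b)$ $t\mapsto\Theta(E_t,-t)$ is monotone along every smooth convex fractional mean curvature flow $(E_t)_{t<0}$;

$(c)$ this function is constant only if the flow is homothetic.
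\end{cor}

\begin{proof}
Along the flow \eqref{flow}, property $(a)$ gives
$$\Theta(K_t,-t)=\Theta\Bigl(e^{\Omega\log R(t)\,J}K,\ \frac1{1+s}\Bigr).$$
This is a periodic function of $\log R(t)$. By $(b)$ it is constant, which contradicts $(c)$.
\end{proof}

\subsection{Tangent flows}
A \emph{tangent flow} of $K_t$ at $(0,0)$ is a limit of the flows $r^{-1}K_{r^{1+s}t}$ along a sequence $r\to0$.

\begin{cor}
Let $N\ge N_0$ and $s<s_0(N)$. The flow \eqref{flow} obeys the type I bound $H_{K_t}\le C|t|^{-s/(1+s)}$. Its tangent flows at $(0,0)$ form a circle of distinct smooth compact flows, and none of them is homothetic.
\end{cor}

\begin{proof}
The bound follows from $H_{K_t}=R(t)^{-s}H_K$. Moreover $r^{-1}K_{r^{1+s}t}=e^{\Omega\log r\,J}K_t$. Since $\Omega\ne0$, the tangent flows are exactly the flows $e^{aJ}K_t$ with $a\in\R$. The result follows from Theorem \ref{main}.
\end{proof}

\begin{remark}
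The dimension has to be large only in the last step of the proof of Theorem \ref{torque}. All the conclusions hold in any dimension $N\ge9$ in which the three inequalities of that theorem are valid.
\end{remark}

\end{document}
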